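\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\wa}{\mathsf a}
\newcommand{\wb}{\mathsf b}

\begin{document}

\title{Selflessness of the free compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the reduced version of one of the quantum groups $A_u(F)$, $A_o(F)$, $A_{aut}(B,\psi)$, with $\psi$ a $\delta$-form. In all the non-amenable cases we construct unitaries of $A$ which converge strongly to a Haar unitary free from $A$. Thus $A$ is selfless and simple, and it is purely infinite when its Haar state is not a trace. We also prove that $A''$ is a full factor, and we compute its type. This covers all the deformation parameters, and the quantum permutation groups on $5$, $6$ and $7$ points.
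\end{abstract}

\maketitle

\section*{Introduction}

The reduced algebras of the universal quantum groups of Van Daele and Wang \cite{vwa}, \cite{wan} are expected to behave like those of the free groups. The first results in this direction are due to Banica \cite{ba2}. He computed the fusion rules of $A_u(F)$, and obtained from them:
\begin{enumerate}
\item An embedding $A_u(F)_{red}\subset C(\mathbb T)*_{red}A_o(F)$, given by $u\to zv$, when $F\bar F\in\mathbb RI_n$ (Theorem 1 (4) in \cite{ba2}).
\item The simplicity of $A_u(F)_{red}$, and a uniqueness property of its Haar state (Theorem 3 in \cite{ba2}).
\end{enumerate}

As noted there, the method used for (2) does not reach $A_o(F)$. Later work has established simplicity and factoriality for $A_o(F)$, and for the quantum automorphism groups, under numerical restrictions on the parameters.

We show here that for $n\geq3$ the free unitary $z$ in (1) can be found, asymptotically, inside $A_o(F)_{red}$ itself. The same phenomenon, which is Robert's selflessness \cite{rob}, occurs for every non-amenable member of the three families. It implies a much stronger form of (2), and removes the numerical restrictions.

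\section{The three families, and the main results}

We consider the following compact quantum groups.
\begin{enumerate}
\item[(U)] $A_u(F)$, with $F\in GL(n,\mathbb C)$ and $n\geq2$. Its defining relations say that $u$ and $F\bar uF^{-1}$ are unitary.
\item[(O)] $A_o(F)$, with $F\in GL(n,\mathbb C)$, $F\bar F\in\mathbb RI_n$ and $n\geq3$. This is the quotient of $A_u(F)$ by $u=F\bar uF^{-1}$.
\item[(S)] $A_{aut}(B,\psi)$, the quantum automorphism group of a $C^*$-algebra $B$ with $5\leq\dim B<\infty$, endowed with a $\delta$-form $\psi$. This means that $\psi$ is a faithful state, and that the multiplication of $B$ is $\delta$ times a coisometry for the associated scalar product. For $B=\mathbb C^N$ we get the quantum permutation group $S_N^+$.
\end{enumerate}

Throughout, $A$ is the reduced $C^*$-algebra of one of these, $A_s$ is the algebra of coefficients, $h$ is the Haar state, and $M=A''$. With $f_s$ being Woronowicz's characters \cite{wor}, we set:
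$$A^0=\overline{\{a\in A_s\mid f_s*a*f_t=a,\ \forall s,t\in\mathbb R\}}$$
This is a $C^*$-subalgebra of the centralizer of $h$. It equals $A$ when $h$ is a trace, that is, when $F$ is proportional to a unitary, or when $\psi$ is a trace.

\begin{theorem}
In each of the cases (U), (O), (S) there are unitaries $z_k\in A^0$ such that, for any noncommutative polynomial $p$ in $z,z^*$ with coefficients in $A$,
$$\lim_{k\to\infty}\|p(z_k)\|=\|p(z)\|\quad,\quad\lim_{k\to\infty}h(p(z_k))=\tilde h(p(z))$$
where $z$ is the generator of $C(\mathbb T)$ in $C(\mathbb T)*_{red}A$, and $\tilde h$ is the free product state.
\end{theorem}

In the terminology of \cite{hkp}, the inclusion $A^0\subset(A,h)$ is selfless. Banica's embedding takes the following sharper form.

\begin{corollary}
Let $F\bar F\in\mathbb RI_n$ with $n\geq2$, and let $u,v$ be the fundamental representations of $A_u(F)_{red}$, $A_o(F)_{red}$. There exist unitaries $z_k\in A_o(F)_{red}$ such that $(z_kv_{ij})$ converges to $(u_{ij})$, for the norms and the Haar integrals of all $*$-polynomials, if and only if $n\geq3$.
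\end{corollary}

As for the simplicity theorem, it becomes:

\begin{theorem}
In each of the cases (U), (O), (S):
\begin{enumerate}
\item Any $C^*$-algebra $A^0\subset A^1\subset A$ is selfless and simple. If $h$ is a trace on $A^1$, then $A^1$ has a unique trace, stable rank one and strict comparison. Otherwise $A^1$ is purely infinite.
\item $h$ is the only state of $A$ which is invariant under conjugation by the unitaries of $A^0$. In particular, a state satisfying $\phi(ab)=\phi(b(f_s*a*f_t))$ on $A_s$, for some $s,t\in\mathbb R$, must be $h$.
\end{enumerate}
\end{theorem}

Let $\Gamma\subset\mathbb R_+^*$ be the group generated by the products of two eigenvalues of $(id\otimes f_1)(u)$, where $u$ is the fundamental representation.

\begin{theorem}
In each of the cases (U), (O), (S), $M$ is a full factor, and $(A^0)'\cap M=\mathbb C$. Its type is $II_1$ if $\Gamma=\{1\}$, $III_\mu$ if $\Gamma=\mu^{\mathbb Z}$ with $0<\mu<1$, and $III_1$ otherwise.
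\end{theorem}

The dimension bounds are optimal. Below them the quantum groups are amenable \cite{ba2}, \cite{ba3}, \cite{ba4}, so the counit is a character of $A$.

\medskip

{\bf Earlier work.} To our knowledge, the best previous results are as follows.

-- In case (U), selflessness was proved for $F=I_n$ by Hayes, Kunnawalkam Elayavalli, Patchell and Robert \cite{hkp}, by using Banica's embedding. Fullness and the type of $M$ were determined for all $F$ by Vaes, in the appendix to \cite{dfy}.

-- In case (O), with $F\bar F=\pm I_n$, Vaes and Vergnioux \cite{vve} proved that $M$ is a full factor when $\|F\|^2\leq Tr(FF^*)/\sqrt5$, and that $A$ is simple when $\|F\|^8\leq\frac38Tr(FF^*)$. Amrutam, Chen and Wasilewski \cite{acw} proved selflessness for $F$ unitary.

-- In case (S), when $\psi$ is a trace and $\dim B\geq8$, Brannan \cite{bra} proved simplicity, factoriality and fullness, and selflessness is in \cite{acw}.

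Thus Theorem 1 is new in all the non-tracial cases, and for $\dim B=5,6,7$. Simplicity and factoriality in cases (O), (S) are new outside the above ranges. The method of \cite{acw} requires a trace, rapid decay and a spectral gap. We use none of these, and the spectral gap comes out at the end. Our starting point is Ozawa's criterion in terms of isometries \cite{oza}, which we verify for a single, well chosen, matrix coefficient.

\medskip

The plan is as follows:

-- Section 2 contains two estimates, coming from the Temperley--Lieb calculus.

-- Section 3 reduces Theorem 1 to the construction of two sequences of vectors.

-- Section 4 constructs these vectors in case (U).

-- Sections 5 and 6 construct them in cases (O) and (S).

-- Section 7 contains the proofs of Corollary 1 and of Theorems 2 and 3.

\medskip

{\bf Conventions and known facts.}

\medskip

{\em (A) Coefficients} \cite{wor}, \cite{ntu}. Scalar products are linear on the right, and $\omega_\eta=\langle\eta,\cdot\,\eta\rangle$. On the space $H_w$ of a unitary representation $w$ we have the positive operator $Q=(id\otimes f_1)(w)$. It commutes with the intertwiners and is multiplicative on tensor products. We put $d_w=Tr(Q)=Tr(Q^{-1})$. For $w$ irreducible and $\xi,\eta\in H_w$, let:
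$$c(\xi,\eta)=d_w^{1/2}\big((Q^{1/2}\eta)^*\otimes1\big)\,w\,(\xi\otimes1)\in A_s$$
By the orthogonality relations, $c(\xi,\eta)\Omega\to\xi\otimes\bar\eta$ identifies $L^2=L^2(A,h)$ with $\bigoplus_wH_w\otimes\overline{H_w}$. We call these summands blocks. The modular operator is $Q\otimes\bar Q$ on each block. If $\xi,\eta$ are fixed by $Q$, then $c(\xi,\eta)\in A^0$.

\medskip

{\em (B) Irreducible representations} \cite{ba1}, \cite{ba2}, \cite{ba3}, \cite{ba4}. Let $H$ be the space of $u\oplus\bar u$ in case (U), the space of $u$ in case (O), and $\ker\psi\subset B$ in case (S). Put $\lambda=\|Q_{|H}\|$. The factors of $H^{\otimes m}$ are called legs. An irreducible $w$ first occurs in a certain power $H^{\otimes|w|}$, with multiplicity one, and we regard $H_w$ as a subspace of this power, with projection $P_w$.

Let $H_m=\bigoplus_{|w|=m}H_w$. A tensor belongs to $H_m$ exactly when it belongs to $H_2$ on each pair of adjacent legs. We write $P$ for the projection $H^{\otimes m}\to H_m$, whatever $m$ is. It absorbs the projections $1\otimes P\otimes1$.

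In cases (O) and (S) the spaces $H_m$ are irreducible, and $P$ is the Jones--Wenzl projection on $m$ and $2m$ strands respectively. In case (U) we have $H=H_\alpha\oplus H_\beta$, and the irreducibles are labelled by the words in the two colours $\alpha,\beta$. If $w$ is alternating, $P_w$ is a Jones--Wenzl projection. If $w$ ends with the first letter of $w'$, or if one of them is empty, then $H_{ww'}=H_w\otimes H_{w'}$. In this case we say that $ww'$ splits at the junction.

\medskip

{\em (C) Conjugation.} There is an antiunitary $J$ on $H$, with $J^2=\pm1$ and $JQ=Q^{-1}J$. We extend it to $H^{\otimes m}$ by reversing the legs. Then $JH_w=H_{\bar w}$ and $c(\xi,\eta)^*=c(JQ^{1/2}\xi,JQ^{1/2}\eta)$. The sum $\sum Q^{1/2}e\otimes Je$ over an orthonormal basis of a subrepresentation of $H^{\otimes m}$ is an invariant vector. For the whole of $H^{\otimes m}$ we denote it by $t_m$. In case (S), $Q$ and $J$ are the modular operator and conjugation of $\psi$.

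Consider the states $\varphi^\pm_w=d_w^{-1}Tr(Q^{\pm1}P_w\,\cdot)$. They are marginals of the above invariant vectors, and so $id\otimes\varphi_w^+$ and $\varphi_w^-\otimes id$ carry intertwiners to intertwiners. It follows that in cases (O), (S) the restriction of $\varphi_L^+$ to the first $m$ legs is $\varphi^+_m$, and the restriction of $\varphi_L^-$ to the last $m$ legs is $\varphi_m^-$. Also, $\varphi_w^\pm(J^{-1}b^*J)=\varphi_{\bar w}^\mp(b)$.

\medskip

{\em (D) Fusion.} Let $w,x$ be irreducible. A component $y\subset w\otimes x$ has multiplicity one, and is determined by its defect $r=|w|+|x|-|y|$. By Frobenius reciprocity, $w,y,r$ determine $x$ as well. In cases (U), (O) the defect is even. Define:
$$R_{2j}=t_j^*\quad,\quad R_{2j+1}=R_1(1\otimes t_j^*\otimes1)$$
Here $R_1:H\otimes H\to H$, needed only in case (S), is $\delta^{-1/2}$ times the multiplication followed by the projection onto $H$. Let $K_r=1\otimes R_r\otimes1$, acting at the junction of the two factors. There is a unique $\gamma>0$ such that
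$$V=\gamma PK_r:H_w\otimes H_x\to H_y$$
is a coisometric intertwiner. We put $D=(d_wd_x/d_y)^{1/2}\geq1$.

\section{Estimates on the intertwiners}

In case (U), call $w$ {\em tame} if it has no three consecutive letters which alternate. In cases (O), (S) all the irreducibles are called tame. The letter $C$ stands for constants which may change from line to line.

\begin{lemma}
There are $C>0$ and $\rho>1$ such that, for $w$ tame and $y\subset w\otimes x$ of defect $r$:
$$\gamma^2\leq CD^{-1}\quad,\quad C^{-1}\rho^{r/2}\leq D\leq C^{r+1}$$
In cases (O), (S) we can take $\rho=\lim d_m^{1/m}$. For a fixed $w$, tame or not, $\gamma$ and $D$ are bounded independently of $x,y$.
\end{lemma}

\begin{proof}
Define $q\in(0,1]$ by $q+q^{-1}=d_u$ in cases (U), (O), and by $q+q^{-1}=\delta$ in case (S). The value $q=1$ can only occur in case (U). Let $[m]=q^{1-m}+q^{3-m}+\ldots+q^{m-1}$.

The number $\Theta=d_y/\gamma^2$ is the quantum trace of $PK_r(P_w\otimes P_x)K_r^*P$, and the first inequality amounts to:
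\begin{equation}\label{theta}
\Theta\geq C^{-1}(d_wd_xd_y)^{1/2}
\end{equation}
Suppose that $P_w,P_x,P_y$ are Jones--Wenzl projections on $i+j$, $j+l$, $i+l$ strands. The dimensions are then $[i+j+1]$, $[j+l+1]$, $[i+l+1]$, and the theta net formula (\cite{kli}, see also \cite{ver}) gives:
$$\Theta=\frac{[i+j+l+1]!\,[i]!\,[j]!\,[l]!}{[i+j]!\,[j+l]!\,[i+l]!}$$
If $q<1$, then $[m]!$ is comparable to $q^{-m(m-1)/2}(1-q^2)^{-m}$, so both sides of \eqref{theta} are comparable to $q^{-(i+j+l)}$. If $q=1$ and $i+j$ is bounded, both sides are comparable to $l+1$. In cases (O), (S) we have moreover $d_m\asymp\rho^m$, with $\rho=q^{-1}$ and $\rho=q^{-2}$ respectively. So $D\asymp\rho^{r/2}$, and these two cases are settled.

In case (U), write $w=w'g$, $x=\bar gx'$, $y=w'x'$. We view $w',g,x'$ as three arms leaving a common centre, each word being made of two arms. If an arm has two equal adjacent letters, we cut it between them and delete the outer part $v$. By (B), both sides of \eqref{theta} get divided by $d_v$. For the same reason we may delete a whole arm, if both words containing it split at the centre.

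When no deletion is possible, the three words are alternating. Indeed, the arms are alternating. If they are all nonempty, inspection of their innermost letters shows that either none or two of the words split at the centre, and in the second case the common arm could be deleted. If one arm is empty and the word made of the other two splits, either of these could be deleted. We are thus reduced to the above formula, with $i+j$ being the length of an alternating subword of $w$. This proves \eqref{theta}.

Finally, for any two words we have $d_{vv'}/d_vd_{v'}=[i+j+1]/[i+1][j+1]\in[\frac1{i+1},1]$, where $i$ is the length of some alternating suffix of $v$, possibly empty. Applying this to $w,x,y$ gives $D\asymp d_g$. Since $g$ is tame of length $r/2$, we have $\sqrt3^{\,r/2}\leq d_g\leq d_u^{r/2}$. For a fixed $w$ the same argument applies, with constants depending on $|w|$.
\end{proof}

The second estimate expresses the fact that $P$ is almost a local operator.

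\begin{lemma}
There is a sequence $\varepsilon_m$ decreasing to $0$ such that, for $v$ tame of length $i+m$ and $\zeta\in H_v\otimes H^{\otimes j}$:
$$\|P\zeta-(1_i\otimes P)\zeta\|\leq\varepsilon_m\|\zeta\|$$
In cases (O), (S) we have $\|(1_i\otimes P)(P\otimes1_j)-P\|\leq\varepsilon_m$ on $H^{\otimes(i+m+j)}$, and so the mirror statement holds as well.
\end{lemma}

\begin{proof}
For Jones--Wenzl projections with $q<1$ overlapping on $m$ strands, the above operator norm is at most $Cq^m$, by Lemma A.4 in the appendix of \cite{vve}. This settles (O) and (S). In case (U), with $m\geq3$, the word $v$ splits between two of its last $m$ letters, say after the $l$-th letter. Both $P\zeta$ and $(1_i\otimes P)\zeta$ are then equal to $(1_l\otimes P)\zeta$.
\end{proof}

\section{Asymptotically free coefficients}

Let $|w|=L$ and $\xi,\eta\in H_w$. For $\zeta\in H_x$ we put:
$$K_r(\xi)\zeta=K_r(\xi\otimes\zeta)\quad,\quad\Lambda_r(\xi)\zeta=V(\xi\otimes\zeta)=\gamma PK_r(\xi)\zeta$$
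Here $\Lambda_r(\xi)=0$ on $H_x$ if $w\otimes x$ has no component of defect $r$. We have $\|\Lambda_r(\xi)\|\leq\|\xi\|$ and $\sum_r\Lambda_r(\xi)^*\Lambda_r(\xi)=\|\xi\|^2$. By decomposing $w\otimes x$, we see that left multiplication on $L^2$ is given by:
\begin{equation}\label{mult}
c(\xi,\eta)=\sum_{r=0}^{2L}X_r\quad,\quad X_r=D\,\Lambda_r(\xi)\otimes\overline{\Lambda_r(\eta)}\ \text{ on }H_x\otimes\overline{H_x}
\end{equation}
This is the decomposition used for rapid decay in \cite{ver}. The operator $X_r$ shifts the length by $L-r$. By (D) it sends distinct blocks into distinct blocks, so norms of products of such operators can be computed block by block.

For $0\leq j\leq L$, let $\nu_j(\xi)$ be the largest Schmidt coefficient of the vector $(1_{L-j}\otimes Q^{1/2})\xi\in H^{\otimes(L-j)}\otimes H^{\otimes j}$. This is the norm of the map $\zeta\to(1\otimes t_j^*)(\xi\otimes\zeta)$ on $H^{\otimes j}$. By Lemma 1, for $w$ tame and $j=\lfloor r/2\rfloor$:
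\begin{equation}\label{haag}
\|\Lambda_r(\xi)\|^2\leq C\rho^{-r/2}\nu_j(\xi)^2\quad,\quad\|X_r\|\leq C\nu_j(\xi)\nu_j(\eta)
\end{equation}
For a unit vector we have $\nu_j(\xi)\leq\lambda^{j/2}$. If in addition $Q\xi=\xi$, then $(1\otimes Q^{1/2})\xi=(Q^{-1/2}\otimes1)\xi$, and so:
\begin{equation}\label{sym}
\nu_j(J\xi)=\nu_{L-j}(\xi)\quad,\quad\nu_j(\xi)\leq\lambda^{\min(j,L-j)/2}
\end{equation}

We now consider sequences indexed by $k$, and we usually omit this index.

\begin{definition}
Let $\sigma\in\mathbb Z$. Two sequences $\xi,\xi'\in H^{\otimes L}$ are $\sigma$-separated if, for $k$ large, there are a projection $E$ on $H$ and a leg $i$, with $i\to\infty$ and $L-i\to\infty$, such that $E_{(i)}\xi=\xi$ and $E_{(i+\sigma)}\xi'=0$. Here $E_{(i)}$ is $E$ acting on the $i$-th leg.
\end{definition}

\begin{proposition}
Let $w=w_k$ be tame, with $L=|w|\to\infty$, and let $\xi,\eta\in H_w$ be unit vectors fixed by $Q$. Assume that:
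\begin{enumerate}
\item[(a)] $\nu_j(\xi)\leq C$ and $\nu_j(\xi)\nu_j(\eta)\leq C\kappa^{\min(j,L-j)}$, with $C$ and $\kappa<1$ independent of $j,k$.
\item[(b)] $\xi,J\xi$ are $\sigma$-separated for all $\sigma$, and $\xi,\xi$ are $\sigma$-separated for all $\sigma\neq0$.
\item[(c)] For any $m$, and any operators $b,b'$ on $H^{\otimes m}$:
$$\omega_\eta(b\otimes1\otimes b')-\varphi_w^+(b\otimes1)\,\varphi_w^-(1\otimes b')\to0$$
\end{enumerate}
Let $c_k=c(\xi,\eta)$, and let $X_r,X_r'$ be the components \eqref{mult} of $c_k$ and of $c_k^*=c(J\xi,J\eta)$. Then $S=\sum_{r<L}X_r$ and $S'=\sum_{r<L}X'_r$ are uniformly bounded, their adjoints tend strongly to $0$, and we have in norm, for any $a\in A$:
$$c_k-S-S'^*\to0,\quad S^*aS\to h(a),\quad S'^*aS'\to h(a),\quad S'^*aS\to0$$
\end{proposition}

\begin{proof}
By \eqref{sym} and (C), the assumptions are unchanged when $w,\xi,\eta$ are replaced by $\bar w,J\xi,J\eta$. So the assertions on $S'$ alone follow from those on $S$.

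\smallskip

{\em Step 1: reduction.} By \eqref{haag} and (a) we have $\|X_r\|\leq C\kappa^{\min(r,2L-r)/2}$. Comparing degrees gives $X_r'^*=X_{2L-r}$, so $c_k-S-S'^*=X_L\to0$. The sums defining $S,S'$ have uniformly small tails. For $r$ fixed, $X_r^*$ kills any given block when $k$ is large, and so $S^*\to0$ strongly.

By density we may take $a=c(\theta,\theta')$, with $\theta,\theta'\in H_v$ and $v$ irreducible. Let $Y_p$ be the components \eqref{mult} of $a$. We claim that for $r,r',p$ fixed, the following operators tend to $0$ in norm:
\begin{enumerate}
\item[(i)] $X'^*_{r'}Y_pX_r$.
\item[(ii)] $X_{r'}^*Y_pX_r$, if $v\neq1$.
\item[(iii)] $X_{r'}^*X_r-\delta_{rr'}\Lambda_r(\xi)^*\Lambda_r(\xi)\otimes1$.
\end{enumerate}
This will suffice, because $\sum_r\Lambda_r(\xi)^*\Lambda_r(\xi)=1$, and the terms of this sum have norm at most $C\rho^{-r/2}$, by \eqref{haag} and (a).

From now on the constants may depend on $r,r',a$, but not on $k$, nor on the block $H_x\otimes\overline{H_x}$ where we work. By Lemma 1, all the scalars $\gamma$ and $D$ involved are bounded. So each product in (i), (ii) is a bounded multiple of $\Xi\otimes\overline{\Xi'}$, where $\Xi,\Xi':H_x\to H_{x'}$ are the following bounded operators:
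$$\Xi=\Lambda_{r'}(\xi')^*\Lambda_p(\theta)\Lambda_r(\xi)\quad,\quad\Xi'=\Lambda_{r'}(\eta')^*\Lambda_p(\theta')\Lambda_r(\eta)$$
Here $(\xi',\eta')$ is $(J\xi,J\eta)$ in (i), and $(\xi,\eta)$ in (ii).

The contraction $K_r$ does not touch the first $L-r$ legs. Thus Lemma 2 gives, on $H_w\otimes H_x$ and for $r\leq m\leq L$:
\begin{equation}\label{loc}
\|PK_r-(1_{L-m}\otimes P)K_r\|\leq C\varepsilon_{m-r}
\end{equation}
The same holds for $\bar w$, and for $r'$.

\smallskip

{\em Step 2: the shifted terms.} Let $\sigma=|v|-p$, and suppose that $\xi,\xi'$ are $\sigma$-separated, by $E$ and $i$. The operator $\Xi$ is a bounded multiple of:
$$P_{x'}\,K_{r'}(\xi')^*\,P\,K_p(\theta)\,P\,K_r(\xi)$$
Take $m=L-\max(i,i+\sigma)$, which tends to $\infty$. By \eqref{loc} we can replace both inner projections by $1_{L-m}\otimes P$, with an error tending to $0$. The new projections commute with $E_{(i)}$ and $E_{(i+\sigma)}$. For $k$ large we also have:
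$$K_r(\xi)=E_{(i)}K_r(\xi),\quad K_p(\theta)E_{(i)}=E_{(i+\sigma)}K_p(\theta),\quad E_{(i+\sigma)}K_{r'}(\xi')=0$$
So the new product vanishes. By (b), this proves (i), and also (ii) for $p\neq|v|$.

\smallskip

{\em Step 3: the case $p=|v|>0$ of (ii).} Now $K_p(\theta')=b\otimes1$, where $b$ acts on the first $p$ legs. The map $\theta'\to\varphi_w^+(b\otimes1)$ is obtained by applying $id\otimes\varphi_w^+$ to the intertwiner $K_p:H_v\otimes H^{\otimes L}\to H^{\otimes L}$. It is therefore an intertwiner $H_v\to\mathbb C$, so it is $0$.

Fix $m\geq p+r+r'$, and consider the following operator, whose norm is at most $C$:
$$W=(1\otimes P_{x'})K_{r'}^*PK_r:H^{\otimes m}\otimes H_x\to H^{\otimes m}\otimes H_{x'}$$
By \eqref{loc}, $\Xi'$ is within $C\varepsilon_{m-r-r'}$ of a bounded multiple of $(\omega_\eta\otimes id)(b\otimes1\otimes W)$. Condition (c) concerns functionals on a fixed finite dimensional algebra, so the convergence there holds in completely bounded norm. Thus, uniformly in $x$:
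$$(\omega_\eta\otimes id)(b\otimes1\otimes W)=\varphi_w^+(b\otimes1)\,(\varphi_w^-\otimes id)(1\otimes W)+o(1)=o(1)$$
Letting $k\to\infty$, and then $m\to\infty$, we obtain (ii).

\smallskip

{\em Step 4: proof of (iii).} Let $V:H_w\otimes H_x\to H_y$ and $V':H_w\otimes H_{x'}\to H_y$ have defects $r,r'$. By \eqref{loc}, $V'^*V$ is within $C\varepsilon_{m-r-r'}$ of the compression of a bounded multiple of $1\otimes W$. By using (c) as above, with $b=1$, we get, uniformly in $x$:
$$\Lambda_{r'}(\eta)^*\Lambda_r(\eta)=(\omega_\eta\otimes id)(V'^*V)=(\varphi_w^-\otimes id)(V'^*V)+o(1)$$
The last slice is an intertwiner $H_x\to H_{x'}$. If $r\neq r'$, then $x\neq x'$ and it vanishes. If $r=r'$ it is a scalar, namely $(\varphi_w^-\otimes\varphi_x^-)(V^*V)=d_y/d_wd_x=D^{-2}$. Together with \eqref{mult}, this gives (iii).
\end{proof}

\begin{proposition}
If sequences as in Proposition 1 exist, the conclusion of Theorem 1 holds.
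\end{proposition}

\begin{proof}
Let $\mathcal T$ be the Toeplitz algebra, with its vacuum state. We use Lemma 12 of \cite{oza} (also stated as Lemma 2.6 in \cite{hkp}): the algebra $\mathcal T*_{red}A$ is the universal $C^*$-algebra generated by $A$ and by an isometry $T$ with $T^*aT=h(a)$, and the free product state is its only state which extends $h$ and vanishes on the elements $aTT^*a^*$.

Fix a free ultrafilter, and consider the norm ultrapower of $B(L^2)$, with the limit of the states $\omega_\Omega$. By Proposition 1, the class of $T_k=(S+S')/\sqrt2$ satisfies the above relations, and $T_k^*a^*\Omega\to0$. We get a state-preserving morphism from $\mathcal T*_{red}A$ to the ultrapower, which is diagonal on $A$. It is injective, because the free product state has a faithful GNS representation.

This morphism maps the semicircular element $T+T^*$ to the class of $(c_k+c_k^*)/\sqrt2\in A^0$. Let $\Phi$ be the distribution function of $T+T^*$, and put:
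$$z=e^{2\pi i\Phi(T+T^*)}\quad,\quad z_k=e^{2\pi i\Phi((c_k+c_k^*)/\sqrt2)}$$
Then $z$ is a Haar unitary, and $C^*(z,A)=C(\mathbb T)*_{red}A$ by \cite{bdy}. The limits in Theorem 1 therefore hold along our ultrafilter. Since it was arbitrary, they are true limits.
\end{proof}

\section{The case of $A_u(F)$}

Here the vectors can be written down explicitly.

\begin{proof}[Proof of Theorem 1 in case (U)]
Take $w=\alpha^{k+1}\beta^{k+2}\alpha^{2k+2}\beta^{2k+1}$, which is tame, of length $L=6k+6$. By (B):
$$H_w=H_\alpha^{\otimes k}\otimes H_{\alpha\beta}\otimes H_\beta^{\otimes k}\otimes H_{\beta\alpha}\otimes H_\alpha^{\otimes2k}\otimes H_{\alpha\beta}\otimes H_\beta^{\otimes2k}$$
The fixed space of $Q$ in $H_\alpha\otimes H_\beta$ has dimension at least $n\geq2$, and $H_{\alpha\beta}$ has codimension 1. So $H_{\alpha\beta}$ contains a unit vector fixed by $Q$, and the same goes for $H_{\beta\alpha}$. In both $\xi$ and $\eta$ we place such vectors in the three corresponding factors.

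The remaining legs form four groups I, II, III, IV, of sizes $k,k,2k,2k$. We join them in pairs of opposite colours, by strings. A string carries the unit vector $d_u^{-1/2}\sum Q^{1/2}e\otimes Je$, where $e$ runs over an orthonormal basis of the colour of its left end. All the pairings below are nested.

-- For $\eta$, we join I to II, and III to IV.

-- For $\xi$, we join I to the second half of IV, II to the first half of III, and the second half of III to the first half of IV.

Both are unit vectors of $H_w$, fixed by $Q$. We check the assumptions of Proposition 1.

(a) The number $\nu_j$ is a product of contributions of the pairs of legs. A string crossing the cut contributes $d_u^{-1/2}\leq2^{-1/2}$, and a pair lying on one side contributes $1$. At most one of the three extra vectors is cut, and it contributes at most $\lambda^{1/2}$. So $\nu_j(\eta)\leq\lambda^{1/2}$. For $\xi$, the number of strings crossing the cut is at least $\min(j,L-j,k)\geq\min(j,L-j)/6$, and (a) follows.

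(b) The first $k+1$ legs of $\xi$ have colour $\alpha$, and the next $k+2$ have colour $\beta$. The first $2k+1$ legs of $J\xi$ have colour $\alpha$. So we can take for $E$ the projection onto $H_\alpha$ or $H_\beta$, with $i=k+1$ or $i=k+2$.

(c) For $m\leq k$, the first $m$ and last $m$ legs of $\eta$ belong to $2m$ different strings. The state on these legs is thus a product state, with density $Q/d_u$ on $H_\alpha$ for the first ones, and $Q^{-1}/d_u$ on $H_\beta$ for the last ones. These are the restrictions of $\varphi_w^+$ and $\varphi_w^-$.

We conclude by Proposition 2.
\end{proof}

\section{Reduced words}

In this section and the next one we are in case (O) or (S). There is no exact splitting here, and we replace it by a supply of elementary tensors in the spaces $H_m$. A {\em letter} is a unit eigenvector of $Q$ in $H$, and a {\em word} is a tensor product of letters. A word is {\em reduced} if it belongs to some $H_m$. We often omit the sign $\otimes$, and we write $Q(\mathsf v)$ for the eigenvalue of a word $\mathsf v$.

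The next lemma is where the full strength of $n\geq3$ and $\dim B\geq5$ is used.

\begin{lemma}
There are two words $\wa,\wb$, of the same length $\ell$, such that:
\begin{enumerate}
\item Any concatenation of copies of $\wa$ and $\wb$ is reduced.
\item $Q(\wa)=\lambda^\ell$.
\item The first letter $g$ of $\wb$ is orthogonal to all the letters of $\wa$.
\item For any large $s$, assumed even in case (O), there is a unit vector $\zeta_s\in H^{\otimes s}$ fixed by $Q$, with $\wa\otimes\zeta_s\otimes J\wa\in H_{s+2\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Case (O).} Here $H_2=t_1^\perp$, so a word $ee'$ is reduced exactly when $e'\perp Je$. Choose a letter $e$ with $Q(e)=\lambda$ and $e\perp\bar e$, where $\bar e=Je$. For $\lambda>1$ the orthogonality is automatic. For $\lambda=1$ we take a zero of the quadratic form $\langle Je,e\rangle$. The space $\{e,\bar e\}^\perp$ is nonzero and stable under $Q$ and $J$. Choose a letter $g$ in it, and put $\bar g=Jg$. Then $\wa=ee$, $\wb=ge$ and $\zeta_{2i+4}=e^ige\bar g\bar e^{\,i+1}$ have the required properties.

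\smallskip

In case (S), $H_2$ is the kernel of the multiplication on $H\otimes H$. We denote the product of $B$ by a dot, and we do not normalize the vectors.

\smallskip

{\em Case (S), with $B=\mathbb C^N$.} Here $\psi$ is uniform, $Q=1$, and $J$ is the complex conjugation. Let $p_i$ be the minimal projections, and put:
$$e=p_1-p_2,\quad e'=p_3-p_4,\quad g=p_3+p_4-2p_5,\quad\wa=e'e,\quad\wb=ge$$
Then (1), (2), (3) hold. Two letters $p_i-p_j$ can be adjacent when their supports are disjoint. Starting from the support $12$, we have the closed walks $12,34,12$ and $12,34,15,23,45,12$, of lengths 2 and 5. So there are closed walks of any large length, which gives (4).

\smallskip

{\em Case (S), with $B$ noncommutative.} Choose matrix units diagonalizing the density of $\psi$. They are eigenvectors of $Q$, and the diagonal ones are fixed. We can label them so that $e=e_{12}$ has eigenvalue $\lambda$. Then $\bar e=e_{21}$ is proportional to $Je$. The projection $p=1-e_{11}-e_{22}$ is nonzero, because $\dim B\geq5$. Choose $\mu,\mu'>0$ such that $g=e_{11}-\mu p$ and $g'=e_{22}-\mu'p$ lie in $\ker\psi$. We have:
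$$e\cdot e=\bar e\cdot\bar e=e\cdot g=g\cdot\bar e=\bar e\cdot g'=g'\cdot e=0$$
So $\wa=eeee$ and $\wb=g\bar eg'e$ satisfy (1), (2), (3), and we can take $\zeta_{2i+1}=e^ig\bar e^{\,i}$. For the even lengths we take $\zeta_{2i+4}=e^i\zeta\bar e^{\,i}$, where:
$$\zeta=egg\bar e-ee\bar e\bar e-\frac{\mu}{\mu'}\,(egg'\bar e-eg\bar eg)$$
This vector is nonzero and fixed by $Q$. Multiplying any two adjacent legs of $e\otimes\zeta\otimes\bar e$ gives $0$, by the above relations and by the following two:
$$g\cdot g-e\cdot\bar e=\mu^2p=\frac{\mu}{\mu'}\,g\cdot g'\quad,\quad g'\cdot\bar e=\bar e=\bar e\cdot g$$
Thus (4) holds.
\end{proof}

Put $Z=Q(\wa)+Q(\wb)$. The words in $\{\wa,\wb\}^i$ form an orthonormal family in $H_{i\ell}$, and so $d_{i\ell}\geq Z^i$. Therefore:
\begin{equation}\label{gap}
\lambda<Z^{1/\ell}\leq\rho
\end{equation}

We can now construct the first of our two vectors.

\begin{lemma}
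For any sequence of even lengths $L\to\infty$ there are, for $L$ large, unit vectors $\xi\in H_L$ fixed by $Q$, such that conditions (a), (b) of Proposition 1 hold for any choice of unit vectors $\eta\in H_L$ fixed by $Q$.
\end{lemma}

\begin{proof}
Let $m=\lfloor\sqrt L\rfloor$, and write $L=2l\ell+2(3m+1)\ell+s$, where $s$ stays bounded and is large enough for Lemma 3 (4). We set:
$$\zeta=\wa^m\wb\wa^{2m}\otimes\zeta_s\otimes J(\wa^{2m}\wb\wa^m)\quad,\quad\xi=Z^{-l/2}\sum_{\mathsf v\in\{\wa,\wb\}^l}Q(\mathsf v)^{1/2}\,\mathsf v\otimes\zeta\otimes J\mathsf v$$
This is a unit vector of $H_L$, fixed by $Q$. Up to a sign, $J\xi$ is given by the same formula, with $\zeta$ replaced by $J\zeta$, which begins with $\wa^{2m}$.

(a) For $j=i\ell$ with $i\leq l$, we have
$$(1_{L-j}\otimes Q^{1/2})\xi=Z^{-i/2}\sum_{\mathsf v\in\{\wa,\wb\}^i}\mathsf v\otimes\xi^{(i)}\otimes J\mathsf v$$
for a certain unit vector $\xi^{(i)}$. So $\nu_{i\ell}(\xi)=Z^{-i/2}$. Moving the cut by one leg multiplies $\nu_j$ by at most $(\lambda\dim H)^{1/2}$, and $\zeta$ has only $O(\sqrt L)$ legs. Hence, for any fixed $\lambda_1$ with $\lambda<\lambda_1<Z^{1/\ell}$, we have $\nu_j(\xi)\leq C\lambda_1^{-j/2}$ for $j\leq L/2$. The same holds for $J\xi$. By \eqref{sym} we obtain (a), with $\kappa=(\lambda/\lambda_1)^{1/2}$.

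(b) Let $E$ be the projection onto $\mathbb Cg$, and $i=(l+m)\ell+1$. The $i$-th leg of $\xi$ carries $g$, and the $m$ preceding legs carry letters of $\wa$. So $\xi,\xi$ are $\sigma$-separated by $(E,i)$ if $\sigma<0$, and by $(1-E,i-\sigma)$ if $\sigma>0$. In $J\xi$, all the legs at distance less than $m$ from $i$ carry letters of $\wa$. So $\xi,J\xi$ are $\sigma$-separated by $(E,i)$, for any $\sigma$.
\end{proof}

\section{The case of $A_o(F)$ and $A_{aut}(B,\psi)$}

It remains to find $\eta$ satisfying (c). We first show that fusing a long vector with anything on its right hardly changes its left end. This is close in spirit to the boundary arguments of \cite{vve} and \cite{kks}.

\begin{lemma}
Given $m$ and $\epsilon>0$, there is $l\geq m$ such that
$$\Big|\sum_r\omega_{\Lambda_r(\theta)\zeta}(b\otimes1)-\omega_\theta(b\otimes1)\Big|\leq\epsilon$$
for all unit vectors $\theta\in H_l$ and $\zeta\in H_N$ with $N\geq l+m$, and all operators $b$ on $H^{\otimes m}$ with $\|b\|\leq1$.
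\end{lemma}

\begin{proof}
Let $\theta'=P(b\otimes1)\theta$. We have:
$$\omega_\theta(b\otimes1)=\langle\theta\otimes\zeta,\theta'\otimes\zeta\rangle=\sum_r\langle\Lambda_r(\theta)\zeta,\Lambda_r(\theta')\zeta\rangle$$
By \eqref{haag}, $\|\Lambda_r(\theta)\|^2$ and $\|\Lambda_r(\theta')\|^2$ are at most $C(\lambda/\rho)^{r/2}$, which is summable by \eqref{gap}. It is therefore enough to show that for $r$ fixed and $l\to\infty$, the vectors $P(b\otimes1)\Lambda_r(\theta)\zeta$ and $\Lambda_r(\theta')\zeta$ are uniformly close. We check that both are within $C\varepsilon_{l-m-r}$ of $\gamma P(b\otimes1)K_r(\theta)\zeta$, with $C$ depending on $r$.

For the first one, Lemma 2 allows us to replace $PK_r(\theta)\zeta$ by $(1_m\otimes P)K_r(\theta)\zeta$. The projection $1_m\otimes P$ commutes with $b\otimes1$, and is then absorbed by the outer $P$.

For the second one, we have $(b\otimes1)\theta\in H^{\otimes m}\otimes H_{l-m}$. So Lemma 2 allows us to replace $\theta'$ by $(P\otimes1_r)(b\otimes1)\theta$. The operators $P\otimes1_r$ and $b\otimes1$ act on legs which are not touched by $K_r$, and the first of them is absorbed by the outer $P$.
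\end{proof}

\begin{lemma}
Given $m$ and $\epsilon>0$, there are arbitrarily large even integers $L$, and unit vectors $\eta\in H_L$ fixed by $Q$, such that for all operators $b,b'$ on $H^{\otimes m}$ of norm at most $1$:
$$|\omega_\eta(b\otimes1\otimes b')-\varphi_m^+(b)\varphi_m^-(b')|\leq3\epsilon$$
\end{lemma}

\begin{proof}
Take $l$ as in Lemma 5. Write $\varphi_l^+=\sum p_i\,\omega_{\theta_i}$, where $(\theta_i)$ is an orthonormal basis of $H_l$ made of eigenvectors of $Q$. These data are now fixed, and $N$ is a large integer.

\smallskip

{\em Step 1: the left halves.} The squared norms of the vectors $\Lambda_r(J\theta_i)\wa^N$, with $0\leq r\leq2l$, add up to 1. Let $\theta_i'$ be the one of largest norm, normalized. The normalizing factor is at most $\sqrt{2l+1}$. Let $\mathcal X$ be the family of the nonzero vectors among:
$$\chi=p_i^{1/2}\Lambda_r(\theta_i)\theta'_i\qquad(0\leq r\leq2l)$$
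Its cardinality is bounded independently of $N$. Each $\chi$ lies in a space $H_{|\chi|}$ with $|\chi|\geq N\ell-2l$, and in case (O) all the lengths $|\chi|$ are even. Moreover:
\begin{enumerate}
\item $Q\chi=\lambda^{N\ell}\chi$, because the eigenvalues of $\theta_i$ and $J\theta_i$ cancel.
\item $\phi(b)=\sum_\chi\omega_\chi(b\otimes1)$ is a state, and $\|\phi-\varphi_m^+\|\leq\epsilon$, by Lemma 5 and (C).
\item Let $E_j$ be the projection onto the tensors ending with $\wa^j$. For $j$ fixed, $\|\chi-E_j\chi\|\to0$ as $N\to\infty$.
\end{enumerate}
To see (3), let $\theta\in H_l$ and $\zeta\in H_{N'}$ be unit vectors. Then $K_r(\theta)$ does not touch the last $N'-l$ legs of $\zeta$. By Lemma 2, $\Lambda_r(\theta)\zeta$ is within $C\varepsilon_{N'-l-j\ell}$ of $\gamma(P\otimes1_{j\ell})K_r(\theta)\zeta$. The operator applied here to $\zeta$ is bounded, and commutes with $E_j$. Using this twice, starting from $E_j\wa^N=\wa^N$, we get (3).

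\smallskip

{\em Step 2: gluing.} Let $N_1$ exceed all the lengths $|\chi|$. Assign to the pairs $(\chi,\chi')\in\mathcal X^2$ distinct positive multiples $i=i(\chi,\chi')$ of $N_1$. For $L$ even and large enough, we can form:
$$\eta_0=\sum_{\chi,\chi'}\chi\otimes\zeta_{\chi\chi'}\otimes J\chi'\quad,\quad\zeta_{\chi\chi'}=\wa^i\wb\wa\otimes\zeta_s\otimes J(\wa^i\wb\wa)$$
Here $s$ is chosen, for each pair, so that the total length is $L$. By (1), $Q\eta_0=\eta_0$.

Consider two different terms. In the one with the smaller $i$, the leg $|\chi|+i\ell+1$ carries $g$. In the other one, this same leg carries a letter of $\wa$. This leg is not among the first or last $m$ ones. So the cross terms vanish, and by (C):
$$\omega_{\eta_0}(b\otimes1\otimes b')=\phi(b)\,\phi(J^{-1}b'^*J)$$
Thus $\eta_0$ is a unit vector, and by (2) it satisfies the required inequality, with $2\epsilon$.

\smallskip

{\em Step 3: projecting.} Fix $j$, and consider one term of $\eta_0$. It is fixed by the projection $P$ acting on the legs of $\chi$, and by the one acting on the legs of $J\chi'$. Now $\wa^j\otimes\zeta_{\chi\chi'}\otimes J\wa^j$ is fixed by $P$. So by (3), our term is fixed up to $o(1)$ by the projection $P$ acting on the legs of $\zeta_{\chi\chi'}$ together with $j\ell$ more legs on each side. By Lemma 2, used twice, the product of these three projections is within $2\varepsilon_{j\ell}$ of the projection onto $H_L$.

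The number of terms is bounded and $j$ is arbitrary. Hence $\|P\eta_0-\eta_0\|\to0$ as $N\to\infty$, uniformly in the choices made in Step 2. For $N$ large, $\eta=P\eta_0/\|P\eta_0\|$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem 1 in cases (O) and (S)]
Apply Lemma 6 with $m=k$ and $\epsilon=1/k$. We get even lengths $L\to\infty$ and vectors $\eta\in H_L$, which satisfy (c), because of the restriction property of $\varphi^\pm$ in (C). Lemma 4 provides $\xi$, and Proposition 2 applies.
\end{proof}

\section{Simplicity and factoriality}

\begin{proof}[Proof of Corollary 1]
For $n\geq3$ we apply Theorem 1 to the $*$-polynomials in the elements $zv_{ij}$, and we use the embedding $u\to zv$ of \cite{ba2}, which preserves the states. For $n=2$ the algebra $A_o(F)_{red}$ has a character. A sequence as in the statement would then produce a character of $A_u(F)_{red}$, which is simple and infinite dimensional.
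\end{proof}

\begin{proof}[Proof of Theorem 2]
By Theorem 1, the inclusion $A^0\subset(A,h)$ is selfless. Theorem 2.5 of \cite{hkp} says that all the intermediate algebras of such an inclusion are selfless, and that:
\begin{equation}\label{dix}
h(a)1\in\overline{conv}\{UaU^*\mid U\in A^0\text{ unitary}\}\quad,\quad\forall a\in A
\end{equation}
Theorem 3.1 of \cite{rob} says that a selfless algebra with a faithful state is simple, that it has a unique trace, stable rank one and strict comparison if the state is a trace, and that it is purely infinite otherwise. This gives (1).

The first assertion in (2) is immediate from \eqref{dix}. A state as in the second assertion satisfies $\phi(ab)=\phi(ba)$ for $a\in A^0$ and $b\in A$, so it is invariant.
\end{proof}

For fullness we need one more lemma, in the spirit of the Akemann--Ostrand property established in \cite{vve}.

\begin{lemma}
In cases (O), (S), the components $X_r$ of a given coefficient $c(\xi,\eta)$ commute, modulo the compact operators, with the right multiplications by the elements of $A_s$.
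\end{lemma}

\begin{proof}
Let $\xi,\eta\in H_w$ and $\theta,\theta'\in H_v$. Right multiplication by $c(\theta,\theta')$ is a finite sum of operators $Y_p$, given by the mirror version of \eqref{mult}. For $|x|$ large, $X_rY_p$ and $Y_pX_r$ map the block of $x$ into the same block $y$. They are given there by
$$(d_wd_xd_v/d_y)^{1/2}\;W_i(\xi\otimes\cdot\otimes\theta)\otimes\overline{W_i(\eta\otimes\cdot\otimes\theta')}\qquad(i=1,2)$$
where $W_1=V(1\otimes V)$ and $W_2=V(V\otimes1)$ are the two coisometries $H_w\otimes H_x\otimes H_v\to H_y$ with the given defects. The scalar in front is bounded.

By Lemma 2, up to an error tending to $0$ as $|x|\to\infty$, the inner projection $P$ in $W_i$ can be replaced by one which avoids the legs involved in the outer contraction. It is then absorbed by the outer $P$. So each $W_i$ is within $o(1)$ of a positive multiple of the same operator $P(1\otimes R_r\otimes1\otimes R_p\otimes1)$. As both have norm 1, we get $\|W_1-W_2\|\to0$. The blocks being finite dimensional, $[X_r,Y_p]$ is compact.
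\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $e\in(A^0)'\cap M$ be a projection. The functional $h(e\cdot e)$ is invariant under the unitaries of $A^0$. By \eqref{dix} it equals $h(e)h$ on $A$, and so on $M$. Evaluating at $1-e$ gives $h(e)h(1-e)=0$. Thus $(A^0)'\cap M=\mathbb C$, and both $M$ and the centralizer of $h$ are factors.

By \cite{co1}, the invariant $S(M)$ is then the spectrum of the modular operator of $h$, and its nonzero part is a closed group. By (A), the eigenvalues of the modular operator lie in $\Gamma$, and include the generators of $\Gamma$. So this group is $\overline\Gamma$, which gives the type.

Fullness in case (U) is the result of Vaes \cite{dfy}, so we assume (O) or (S). For $s=s^*\in A^0$, let $s'$ be the right multiplication by $s$, that is, the conjugate of $s$ by the modular conjugation of $h$. By Theorem 1 there are unitaries $U_1,\ldots,U_{49}\in A^0$ with $h(U_i^*U_j)$ as close to $\delta_{ij}$ as we want. With the notations of section 3, and for $k$ large, put:
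$$G_i=U_iT_kU_i^*\quad,\quad s_i=U_i(c_k+c_k^*)U_i^*/\sqrt2\in A^0$$
The following relations hold up to errors which can be made arbitrarily small. By Proposition 1 we have $G_i^*G_j=\delta_{ij}$ and $s_i=G_i+G_i^*$. So the row $(G_i)$ has norm 1, and $\|s_i\|\leq2$. It follows that $\|\sum G_i^2\|\leq7$ and $\|\sum G_is_i'\|\leq14$. The first bound gives $\sum s_i^2\geq49-14=35$, and likewise $\sum s_i'^2\geq35$. By Lemma 7, $s_i'$ commutes with $G_i$ modulo the compact operators, so the second bound shows that $\sum s_is_i'$ has essential norm at most $28$. Hence, in the Calkin algebra:
$$\sum_i(s_i-s_i')^2\geq70-56>0$$

This positive operator therefore has a finite dimensional kernel, and $0$ is isolated in its spectrum. A vector killed by all the operators $s-s'$, with $s=s^*\in A^0$, is invariant under conjugation by the unitaries of $A^0$. By \eqref{dix} it is a multiple of $\Omega$. So after adding finitely many elements $s_i$, the kernel becomes $\mathbb C\Omega$, and we obtain:
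$$\|a-h(a)1\|_2^2\leq C\sum_i\|s_ia-as_i\|_2^2\quad,\quad\forall a\in M$$
Thus the bounded central sequences of $M$ are trivial, and $M$ is full \cite{co2}.
\end{proof}

\end{document}
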